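# Locating the Random Quantum $k$-SAT Threshold with Coupled Peeling Decoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random quantum $k$-SAT asks whether $\alpha n$ random rank-one constraints, each acting on $k$ of $n$ qubits, have a common solution. The known bounds on the critical density differ by a factor that grows with $k$. In this paper, we prove that the threshold is $(1+O(k^{-1/5}))\,2^k/(ek^2)$, and that $2^k$ is replaced by $q^k$ for sites of any fixed dimension $q$. It follows that the degree bound of the quantum Lovász local lemma is asymptotically tight for qubits. The proof treats an instance as a coupled family of peeling decoders, one for each basis state. Density evolution (DE) in a high-rate limit gives the constant $1/e$. The positions where peeling succeeds then act as a boundary from which a vanishing fraction of the constraints clears all the others.

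## I. Introduction

Random $k$-SAT is the standard example of a constraint satisfaction problem with a phase transition. Its critical density is asymptotic to $2^k\ln 2$ clauses per variable [1] and is known exactly for large $k$ [2]. In 2006, Bravyi defined a quantum version in which each clause forbids one vector in the state space of $k$ qubits [3]. An instance is satisfiable when the corresponding local Hamiltonian is frustration-free. Laumann, Moessner, Scardicchio, and Sondhi introduced the random ensemble and found its threshold for $k=2$ [4]. Locating the threshold for larger $k$ has been the central question about this ensemble since then.

Product-state solutions disappear below density $1$ [5]. Ambainis, Kempe, and Sattath proved a quantum local lemma and used it to show that entangled solutions persist up to density $2^k/(12ek^2)$ [6]. In the other direction, Bravyi, Moore, and Russell obtained an upper bound of about $0.573\cdot 2^k$ for large $k$ [7]. We also recall a 2026 preprint that reduces the upper bound to order $2^k/k$ by following the dimension of the solution space as constraints are added [8]. Sattath *et al.* extended Shearer's criterion to quantum constraints, evaluated it on random instances with the cavity method, and raised the question of its tightness [9]. He *et al.* proved tightness when the local dimensions may be chosen large enough for the given hypergraph [10], which does not cover qubits.

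In this paper, we show that the threshold is asymptotic to $2^k/(ek^2)$. To our knowledge, even its order of magnitude was not previously known. The main contribution is the upper bound.

The method has a parallel in coding theory. Jian, Pfister, and Narayanan showed that a hard-decision decoder can be asymptotically optimal when its component constraints have high rate [11]. Their analysis has two parts. First, DE for the decoder reduces to a scalar Poisson recursion, as in [12], [13]. Second, many copies of the system are spatially coupled [14], [15]. A constraint next to a solved boundary sees fewer unknowns, so decoding advances through positions where it would otherwise stall.

Our proof has two similar parts. A quantum clause is a component constraint of very high rate, since it removes one dimension out of $2^k$. We attach a peeling decoder to each of the $2^n$ coefficients of the unknown state. Its scaled DE recursion is $z\mapsto\rho e^z$, with $\rho=\alpha k^2/2^k$, and it diverges when $\rho>1/e$. This alone is insufficient, because the decoder still stalls at exponentially many positions. We therefore reserve a few constraints to couple the positions. The coupling graph is a Hamming cube in place of a chain, and an eigenvalue estimate takes the place of the potential function used in [11].

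Several ingredients are borrowed. The reduction to a convenient choice of constraints is the geometrization principle of [4]. Passing to leading coefficients is the usual degeneration to an initial subspace. Our lower bound combines the induction behind [6], [9] with a sharper form of the treatment of high-degree qubits in [6].

## II. Ensembles and Decoding Algorithms

This section defines the ensembles and two decoders whose joint success certifies unsatisfiability. Throughout, $q\ge2$ is fixed, and $q=2$ is the qubit case. We assume that $k$ exceeds a constant depending only on $q$, and that $n$ is large in terms of $k$ and $q$. The notation $o(1)$ and the phrase "with high probability" (w.h.p.) refer to $n\to\infty$ with $k$ fixed. Let

$$
\alpha_k\triangleq\frac{q^k}{ek^2},\qquad \epsilon\triangleq k^{-1/5}.
$$

### A. Ensembles

There are $n$ *sites*, each with state space $\mathbb C^q$. A vector $\Psi\in(\mathbb C^q)^{\otimes n}$ has one coefficient $\Psi(x)$ for each *position* $x\in\mathbb Z_q^n$. We write $\langle s|$ for a coordinate functional.

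**Definition 1.** A *constraint* consists of a $k$-set $J\subseteq[n]$, called its *support*, and a linear functional $\varphi$ on $(\mathbb C^q)^{\otimes J}$. A vector $\Psi$ satisfies it if the contraction $\varphi\Psi\in(\mathbb C^q)^{\otimes([n]\setminus J)}$ is zero. An instance is *satisfiable* if some nonzero vector satisfies all its constraints. The $(n,k,\alpha)$ ensemble has $\lfloor\alpha n\rfloor$ independent constraints, each with a uniform support and a uniform unit functional.

A list of supports is called *frustrated* if some choice of functionals on them is unsatisfiable. This property is preserved when supports are added.

**Fact 2** ([4]). On a frustrated list, almost every choice of functionals is unsatisfiable.

*Proof.* Unsatisfiability means that the stacked constraint matrix has full column rank. Some maximal minor is therefore a nonzero polynomial in the coefficients of the functionals, and its zero set has measure zero. Rescaling the functionals does not change the rank. ∎

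**Definition 3.** The *two-batch ensemble* consists of two independent lists of independent uniform supports. Their lengths are Poisson with means $(1+\epsilon/2)\alpha_kn$ and $\epsilon\alpha_kn/4$. Each support $J$ in the first batch receives an independent uniform label $s\in\mathbb Z_q^J$. Any pair $c=(J,s)$ is called a *check*, and it is *present* if it occurs in the first batch.

The checks are present independently, each with probability

$$
p=1-\exp\left(-\frac{\rho n}{k^2\binom nk}\right),\qquad \rho\triangleq\frac{1+\epsilon/2}{e}.\tag{1}
$$

### B. Peeling at a Single Position

Fix a position $x$. A check $(J,s)$ is *active at $x$ with residual set* $T\subseteq J$ if

$$
x_j=s_j+1\ \text{ for }j\in T,\qquad x_j=s_j\ \text{ for }j\in J\setminus T.
$$

For each pair $T\subseteq J$, exactly one label has this property.

The decoder marks a site when it is the last unmarked site in the residual set of a present check. It reports a conflict when all residual sites of a present check have been marked through other checks. We accept only derivations that are fully extrinsic, in the following sense.

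**Definition 4.** A *$v$-tree* at $x$ is defined recursively. It consists of a present active check $(J,s)$ whose residual set $T$ contains $v$, together with a $u$-tree for every $u\in T\setminus\{v\}$. These subtrees must use pairwise disjoint sets of sites, and the $u$-tree must meet $J$ only in $u$. A *conflict tree* is defined in the same way, except that its top check has a $u$-tree for every $u\in T$. A position is *cleared* if it has a conflict tree. The set of uncleared positions is denoted by $\Sigma$.

Choose distinct numbers $\theta_c\in(0,1]$, one for each check. For $0<\delta\le1$, give the check $c=(J,s)$ the product functional

$$
\varphi_c^{\delta}\triangleq\bigotimes_{j\in J}\bigl(\langle s_j|+\delta\theta_c\langle s_j+1|\bigr).\tag{2}
$$

**Lemma 5.** If a unit vector $\Psi$ is annihilated by $\varphi_c^\delta$ for all present checks, then $|\Psi(x)|\le 2^n\delta$ for every $x\notin\Sigma$.

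*Proof.* Take a conflict tree at $x$. Its sites are of two kinds. An *inner* site lies in exactly two of its checks and is residual in both. An *outer* site lies in exactly one check and is not residual there.

Contract each outer site with its factor in (2). At each inner site $j$, apply the coordinate projection onto the plane spanned by $|x_j-1\rangle$ and $|x_j\rangle$. Call the result $\Psi'$. Both factors at an inner site depend only on these two coordinates, and operations on different sites commute. Hence, for every check in the tree, the product of its factors on its residual set annihilates $\Psi'$.

We claim that, for each $u$-tree inside the conflict tree, the factor at $u$ of its top check annihilates $\Psi'$ by itself. This is immediate when the residual set is $\{u\}$.

Suppose the claim holds at $u$. Then $\Psi'$ has a tensor factor $w_u$ at that site, where $w_u$ spans the kernel of $\langle x_u-1|+\delta\theta_c\langle x_u|$ in the plane. The other check $c'$ at $u$ has $\theta_{c'}\ne\theta_c$, so its factor is nonzero on $w_u$. This factor can therefore be cancelled from the equation of $c'$. Cancelling the factors at all children of a check proves the claim by induction.

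At the top of the conflict tree every factor cancels, so $\Psi'=0$. One coordinate of this equation is

$$
\Bigl(\bigotimes_{j\text{ outer}}\bigl(\langle x_j|+\delta\theta_{c(j)}\langle x_j+1|\bigr)\otimes\bigotimes_{j\text{ not outer}}\langle x_j|\Bigr)\Psi=0,
$$

where $c(j)$ is the check containing $j$. Its expansion consists of $\Psi(x)$ and fewer than $2^n$ terms of modulus at most $\delta$. ∎

### C. The Coupled Decoder

For a support $J$, a *$J$-window* is a set of $q^k$ positions that agree outside $J$. A constraint on $J$ imposes one linear equation on each $J$-window.

Let $J_1,\dots,J_m$ be the second batch, and set $\Sigma_0=\Sigma$. At step $i$, the coupled decoder visits every $J_i$-window that meets $\Sigma_{i-1}$ and deletes the lexicographically first position of $\Sigma_{i-1}$ in it. The remaining set is $\Sigma_i$.

**Lemma 6.** If $\Sigma_m=\emptyset$, then the two batches together are frustrated.

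*Proof.* We show by downward induction on $i$ that there are functionals on $J_{i+1},\dots,J_m$ with no nonzero solution supported on $\Sigma_i$. This is trivial for $i=m$.

Assume it for $i$ and fix those functionals. Let $\nu(y)$ be the lexicographic rank of $y\in\mathbb Z_q^{J_i}$, and put the functional $\sum_y\delta^{\nu(y)}\langle y|$ on $J_i$. Suppose that, for every $\delta\in(0,1]$, the enlarged system has a unit solution $\Psi_\delta$ supported on $\Sigma_{i-1}$. The equation of each window gives $|\Psi_\delta(x)|\le q^k\delta$ at the deleted position $x$. A limit point as $\delta\to0$ is then a unit vector supported on $\Sigma_i$ that satisfies the later constraints. This is a contradiction, so some $\delta$ establishes the statement for $i-1$.

Now fix the functionals obtained for $i=0$ and use (2) on the first batch. If the whole instance had a unit solution for every $\delta$, Lemma 5 would give a limit point supported on $\Sigma_0$ that satisfies the second batch. This is again a contradiction. ∎

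## III. Summary of Main Results

The following theorem locates the transition.

**Theorem 7.** For every $q\ge2$, there is a $k_0$ such that the following hold for all $k\ge k_0$.

1. If $\alpha\le(1-k^{-1/5})\,q^k/(ek^2)$, then the $(n,k,\alpha)$ ensemble is satisfiable w.h.p., and its solution space has dimension at least $\bigl(q(1-2/k)\bigr)^n$.
2. If $\alpha\ge(1+k^{-1/5})\,q^k/(ek^2)$, then it is unsatisfiable w.h.p.

*Proof.* See Section VI-C. ∎

The same argument settles the corresponding worst-case question. The *degree* of a site is the number of constraints containing it. Let $D_q(k)$ be the largest $D$ such that every instance of maximum degree at most $D$ is satisfiable.

**Corollary 8.** For $k\ge k_0$,

$$
\left\lfloor\frac{q^k}{ek}\right\rfloor\le D_q(k)<(1+k^{-1/5})\frac{q^k}{ek}.
$$

*Proof.* See Section VI-C. ∎

**Remark 9.** For qubits, the lower bound in Corollary 8 is due to [6]. The classical counterpart of $D_2(k)$ is asymptotic to $2^{k+1}/(ek)$ [16]. Quantum constraints therefore lower the worst-case degree bound by a factor of $2$, while they lower the random threshold by a factor asymptotic to $(e\ln2)k^2$.

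The proof is organized as follows. Section IV bounds the probability that peeling fails at one position. Section V shows that the coupled decoder removes the remaining positions. Section VI adds the matching lower bound and completes the argument.

## IV. Density Evolution

### A. High-Rate Scaling Limit

Fix a position and a set $T$ of $j$ sites. By (1), the expected number of present checks with residual set $T$ is

$$
p\binom{n-j}{k-j}=(1+o(1))\,\frac{\rho n}{k^2}\cdot\frac{k(k-1)\cdots(k-j+1)}{n^j}.\tag{3}
$$

Suppose that $zn/k$ sites are marked. Summing (3) over sets with one unmarked site and $j-1$ marked sites gives roughly $(n/k)\rho z^{j-1}/(j-1)!$. This suggests the recursion $z\mapsto\rho e^z$, whose threshold is

$$
\sup_{z>0}ze^{-z}=\frac1e .
$$

For the rigorous analysis, we truncate the series and leave some slack. Define

$$
R\triangleq\lceil\ln k\rceil,\qquad \eta\triangleq\frac{\epsilon}{10},\qquad f(z)\triangleq\rho\sum_{i=0}^{R-1}\frac{z^i}{i!}.
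$$

**Lemma 10.** There is a sequence $0=z_0<z_1<\dots<z_L$, independent of $n$, with $z_1\ge1/3$, $z_{L-1}=\sqrt k$, $z_L=2\sqrt k$, and

$$
z_t\le(1-3\eta)f(z_{t-1})\qquad(1\le t\le L).\tag{4}
$$

*Proof.* For $0\le z\le6$, the omitted tail of the exponential series is at most $e^z6^R/R!\le e^z/k$. Since $e^z\ge ez$, we get $f(z)\ge(1+\epsilon/2)(1-1/k)z$. For $z\ge6$, we have $f(z)\ge z^2/(2e)\ge 3z/e$. In both cases,

$$
(1-3\eta)f(z)\ge(1+\eta)z .
$$

The iteration $z_t=\min\{\sqrt k,(1-3\eta)f(z_{t-1})\}$ starts with $z_1=(1-3\eta)\rho\ge1/3$, so it reaches $\sqrt k$ in finitely many steps. One further step to $2\sqrt k$ satisfies (4), because $f(\sqrt k)\ge k/(2e)$. ∎

### B. Probability of Decoding Failure

We will need to run the decoder at several positions with disjoint sets of checks. Call a deterministic family $\mathcal F$ of checks *ample at $x$* if, for every $T$ with $1\le|T|\le R$, it contains at least a fraction $1-1/k$ of the checks that are active at $x$ with residual set $T$. Let

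$$
\beta\triangleq\frac{\eta^2}{2k}.
$$

**Lemma 11.** If $\mathcal F$ is ample at $x$, then the probability that its present checks contain no conflict tree at $x$ is at most $e^{-\beta n}$. The required size of $n$ does not depend on $x$ or $\mathcal F$.

*Proof.* See Appendix A. ∎

**Remark 12.** Since $\beta$ is much smaller than $\ln q$, a union bound over positions fails. This is not a defect of the estimate. With probability $e^{-\Theta(n/k)}$, no present check has a residual set of size at most one at $x$, and peeling cannot start.

## V. The Coupled System

A window that contains few uncleared positions loses a large fraction of them in one step. In this section, we show that the cleared positions form so extensive a boundary that this effect persists throughout coupled decoding.

### A. Decoding Speed

Let $\Pi_J$ be the orthogonal projection that averages a function on $\mathbb Z_q^n$ over each $J$-window, and let $P\triangleq\mathbb E_J\Pi_J$ for a uniform support $J$. The matrix $P$ is symmetric and positive semidefinite. It is the transition matrix of the walk that resamples $k$ random coordinates at each step. Let $\Lambda$ be the largest eigenvalue of its principal submatrix $P_\Sigma$, with $\Lambda=0$ if $\Sigma$ is empty.

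**Lemma 13.** For every nonempty $S\subseteq\Sigma$, the expected number of $J$-windows meeting $S$ is at least $|S|/(q^k\Lambda)$.

*Proof.* Let $N_J$ be this number of windows. By the Cauchy–Schwarz inequality,

$$
|S|^2\le N_J\sum_{W}|S\cap W|^2=N_J\,q^k\langle 1_S,\Pi_J1_S\rangle,
$$

where $W$ ranges over the $J$-windows. Jensen's inequality then gives

$$
\mathbb E N_J\ge\frac{|S|^2}{q^k\langle1_S,P1_S\rangle}\ge\frac{|S|}{q^k\Lambda}.\qquad∎
$$

### B. Strength of the Boundary

**Lemma 14.** Over the choice of the first batch, $\Pr(\Lambda>k^{-3})\le e^{-n}$.

*Proof.* Set $\tau=\lceil nk^{-3/2}\rceil$ and $M=k^2$. Run the walk from a uniform position, independently of the checks, and let $x^{(i)}$ be its position after $i\tau$ steps. For each realization of the first batch,

$$
\Lambda^{M\tau}\le\operatorname{tr}P_\Sigma^{M\tau}\le q^n\Pr_{\rm walk}\bigl(x^{(1)},\dots,x^{(M)}\in\Sigma\bigr).\tag{5}
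$$

Call an index $i\in[M]$ *fresh* if $x^{(i)}$ differs from every $x^{(h)}$, $1\le h<i$, in at least $n/(8\sqrt k)$ sites.

*Indices are usually fresh.* Between $x^{(i-1)}$ and $x^{(i)}$, the walk draws $k\tau\ge n/\sqrt k$ sites. Each draw repeats an earlier site of this block with conditional probability at most $2/\sqrt k$. Hence at least half of the draws are repeats with probability at most

$$
2^{k\tau}(2/\sqrt k)^{k\tau/2}\le e^{-n/\sqrt k}.
$$

Otherwise, at least $n/(2\sqrt k)$ sites receive independent uniform values. Each differs from the corresponding value of $x^{(h)}$ with probability at least $1/2$. By Hoeffding's inequality, fewer than a quarter of them differ with probability at most $e^{-n/(16\sqrt k)}$. Therefore, conditionally on the walk up to $x^{(i-1)}$,

$$
\Pr(i\text{ is not fresh})\le2Me^{-n/(16\sqrt k)}\le e^{-\beta n}.\tag{6}
$$

*Fresh indices give independent decoders.* Fix the walk. Let $\mathcal A_i$ be the set of checks active at $x^{(i)}$ with at most $R$ residual sites, and let

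$$
\mathcal F_i=\mathcal A_i\setminus\bigcup_{h<i}\mathcal A_h .
$$

These families are disjoint. We claim that $\mathcal F_i$ is ample at $x^{(i)}$ when $i$ is fresh.

Fix $T$ with $1\le|T|\le R$, and choose a uniform check $(J,s)$ that is active at $x^{(i)}$ with residual set $T$. Then $J\setminus T$ is a uniform $(k-|T|)$-subset of $[n]\setminus T$, and $s$ agrees with $x^{(i)}$ on it. If the check belongs to $\mathcal A_h$, then $x^{(i)}$ and $x^{(h)}$ differ on at most $R$ sites of $J\setminus T$. A union bound over $h$ and over the choice of $R$ exceptional sites shows that the check lies outside $\mathcal F_i$ with probability at most

$$
Mk^R\left(1-\frac1{9\sqrt k}\right)^{k-2R}\le\frac1k .
$$

This proves the claim.

Disjoint families of checks are independent. By Lemma 11, the probability that all the $x^{(i)}$ lie in $\Sigma$, given the walk, is at most $\prod_{i\text{ fresh}}e^{-\beta n}$. Averaging one index at a time with (6), and then using (5), we obtain

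$$
\mathbb E\,\Lambda^{M\tau}\le q^n\bigl(2e^{-\beta n}\bigr)^M .
$$

Finally, $M\tau=\sqrt k\,n+O(1)$ and $\beta M=k^{3/5}/200$. Markov's inequality gives

$$
\Pr(\Lambda>k^{-3})\le\exp\left(n\Bigl(3\sqrt k\ln k+\ln q-\frac{k^{3/5}}{200}+o(1)\Bigr)\right)\le e^{-n}.\qquad∎
$$

## VI. Bounds on the Satisfiability Threshold

### A. The Upper Bound

**Lemma 15.** The two-batch ensemble is frustrated with probability at least $1-2e^{-n}$.

*Proof.* Condition on a first batch with $\Lambda\le k^{-3}$. Every $\Sigma_i$ is a subset of $\Sigma$, so Lemma 13 applies at each step and gives

$$
\mathbb E\bigl[|\Sigma_i|\,\big|\,\Sigma_{i-1}\bigr]\le(1-k^3q^{-k})\,|\Sigma_{i-1}| .
$$

The number $m$ of steps is an independent Poisson variable with mean $\epsilon\alpha_kn/4$. Thus,

$$
\mathbb E|\Sigma_m|\le q^n\exp\left(-\frac{\epsilon kn}{4e}\right)\le e^{-n}.
$$

The result follows from Markov's inequality and Lemmas 6 and 14. ∎

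### B. The Lower Bound

The next statement is a form of the quantum local lemma [6], [9]. We include its short proof.

**Lemma 16.** Consider constraints on $N$ sites whose supports $J_c$ have sizes between $1$ and $k$. Suppose that every site $j$ satisfies

$$
\sum_{c:\,j\in J_c}q^{-|J_c|}\le\frac1{ek}.\tag{7}
$$

Then the solution space has dimension at least $\bigl(q(1-1/k)\bigr)^N$.

*Proof.* For a set $U$ of sites, let $V(U)\subseteq(\mathbb C^q)^{\otimes U}$ be the solution space of the constraints supported in $U$. Put $Z(U)=q^{-|U|}\dim V(U)$, so that $Z(\emptyset)=1$. We prove by induction on $|U|$ that $Z(U)\ge(1-1/k)Z(U\setminus\{j\})$ for all $j\in U$.

The space $V(U)$ is the common kernel, inside $V(U\setminus\{j\})\otimes\mathbb C^q$, of the constraints with $j\in J_c\subseteq U$. Each of them maps this space into $V(U\setminus J_c)$. Hence,

$$
Z(U)\ge Z(U\setminus\{j\})-\sum_{c:\,j\in J_c\subseteq U}q^{-|J_c|}Z(U\setminus J_c).
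$$

By induction,

$$
Z(U\setminus J_c)\le(1-1/k)^{-(k-1)}Z(U\setminus\{j\})\le e\,Z(U\setminus\{j\}).
$$

Condition (7) completes the step. ∎

Maximum degree $k\alpha_k$ is enough for (7). The random ensemble has a small fraction of sites with larger degree, and we fix their states in advance.

**Lemma 17.** Let $\alpha\le(1-\epsilon)\alpha_k$ and $\xi\triangleq(eq)^{-8k}$. In the $(n,k,\alpha)$ ensemble there is, w.h.p., a set $H$ of at most $k\xi n$ sites with the following properties.

1. The constraints supported in $H$ have a nonzero product solution.
2. Every other constraint has at most one site in $H$.
3. Every site outside $H$ has degree at most $k\alpha_k-q$ and lies in at most one constraint that meets $H$.

*Proof.* See Appendix B. ∎

### C. Proof of the Main Theorem

*Proof of Theorem 7.* For the first part, take $H$ from Lemma 17 and substitute its product solution into all constraints. The constraints supported in $H$ are satisfied. The others become constraints on $k$ or $k-1$ sites outside $H$, and each site lies in at most one shortened constraint. The left side of (7) is therefore at most

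$$
(k\alpha_k-q)q^{-k}+q^{1-k}=\frac1{ek}.
$$

By Lemma 16, the solution space has dimension at least

$$
\bigl(q(1-1/k)\bigr)^{(1-k\xi)n}\ge\bigl(q(1-2/k)\bigr)^n .
$$

For the second part, the total length of the two batches is Poisson with mean $(1+3\epsilon/4)\alpha_kn$. It is at most $\lfloor\alpha n\rfloor$ w.h.p. We can thus couple the ensembles so that, w.h.p., the supports of the $(n,k,\alpha)$ ensemble include both batches. Lemma 15 and Fact 2 give unsatisfiability. ∎

*Proof of Corollary 8.* The lower bound follows from Lemma 16. For the upper bound, each degree in the two-batch ensemble is Poisson with mean $(1+3\epsilon/4)k\alpha_k$. By Chebyshev's inequality, it is at most $(1+\epsilon)k\alpha_k$ with probability at least $1/2$.

These $n$ events are decreasing functions of the independent multiplicities of the supports. By Harris's inequality, they hold together with probability at least $2^{-n}$. This exceeds the failure probability $2e^{-n}$ in Lemma 15. Hence some frustrated list has maximum degree at most $(1+\epsilon)k\alpha_k$. ∎

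## VII. Conclusion

The satisfiability threshold of random quantum $k$-SAT has been determined up to a factor tending to one with $k$, for every fixed local dimension. It coincides to this accuracy with both the DE threshold of a peeling decoder and the local lemma bound. Across the window in Theorem 7, the dimension of the solution space falls from at least $(q(1-2/k))^n$ to zero. The constraints used for coupling form a vanishing fraction of the total, like the rate loss of a long spatially coupled code.

The result is asymptotic in $k$. We have not optimized $k_0$ or the error term. The argument does not determine the threshold for small values such as $k=3$, nor does it prove that a limiting critical density exists for each fixed $k$.

## Appendix A: Proof of Lemma 11

Take the sequence from Lemma 10 and put $n_t=\lfloor z_tn/k\rfloor$. We run $L$ rounds and store one $v$-tree for each marked site $v$. Round $t$ ends when the total number of marked sites reaches $n_t$. A tree made in round $t$ has depth at most $t$, so every stored tree has at most $K$ sites, for some $K$ independent of $n$.

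*The procedure.* Let $\ell=\lceil\ln n\rceil$. During round $t$, call a site *saturated* if it lies in $\ell^t$ stored trees. A check in $\mathcal F$ is *admissible* if it meets three conditions:

- It is active at $x$ with residual set $\{v\}\cup B$, where $v$ is unmarked and $B$ consists of at most $R-1$ sites marked in earlier rounds.
- Together with the stored trees of $B$, it satisfies the disjointness conditions for a $v$-tree.
- The resulting tree contains no saturated site.

We repeatedly query an admissible check that has not been queried before. If it is present, we mark $v$ and store its tree. The round *stalls* if no such check remains before $n_t$ sites are marked. By the third condition, each site lies in at most $\ell^t$ stored trees after round $t$.

*Counting admissible checks.* At any moment of round $t$, at most $Kn/\ell^t=o(n)$ sites are saturated. At most $\ell^{t-1}\cdot Kn/\ell^t=o(n)$ trees from earlier rounds contain a saturated site. Each such earlier tree, saturated or not, meets at most $K\ell^{t-1}=o(n)$ of the others.

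Also, $n_{t-1}$ is proportional to $n$ when $t\ge2$, while $B$ is empty when $t=1$. It follows that, for each size of $B$, the last two conditions exclude only a fraction $o(1)$ of the checks satisfying the first.

There are at least $(1-2/\sqrt k)n$ choices of $v$, and $\binom{n_{t-1}}{i}$ choices of $B$ with $|B|=i$. By ampleness and (3), the number $A$ of admissible checks satisfies

$$
pA\ge\Bigl(1-\frac2{\sqrt k}\Bigr)\Bigl(1-\frac1k-o(1)\Bigr)\Bigl(1-\frac{R^2}k\Bigr)f(z_{t-1})\frac nk\ge(1-\eta)f(z_{t-1})\frac nk .
$$

Thus $A\ge Q_t\triangleq\lceil(1-\eta)f(z_{t-1})n/(kp)\rceil$.

*Probability of stalling.* No check is queried twice. The answers can therefore be viewed as an initial segment of an infinite sequence of independent Bernoulli$(p)$ variables, and each positive answer marks one site.

If round $t$ stalls, then all currently admissible checks have been queried, in this round or an earlier one. So the first $Q_t$ answers contain fewer than $n_t$ successes. Their mean $\mu=pQ_t$ satisfies $\mu\ge n/(3k)$ and $n_t\le(1-2\eta)\mu$, by Lemma 10. The Chernoff bound shows that round $t$ stalls with probability at most

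$$
e^{-2\eta^2\mu}\le e^{-2\eta^2n/(3k)}.\tag{8}
$$

*Finding a conflict.* Suppose that no round stalls. The last round marks $(1+o(1))n/\sqrt k$ sites. Consider the checks of $\mathcal F$ whose residual set is a pair of these sites. None has been queried, because a queried check has at most one residual site outside those marked in the first $L-1$ rounds.

Each stored tree meets at most $K\ell^L=o(n)$ others. Hence all but a fraction $o(1)$ of these checks would, if present, join two stored trees into a conflict tree. By ampleness and (3) with $j=2$, the expected number of present checks of this kind is at least $(1-\eta)\rho n/(2k)$. The probability that there is none is at most $e^{-(1-\eta)\rho n/(2k)}$, which is smaller than the right side of (8).

The total failure probability is at most $(L+1)e^{-2\eta^2n/(3k)}\le e^{-\beta n}$. All estimates are uniform in $x$ and $\mathcal F$. ∎

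## Appendix B: Proof of Lemma 17

Let $H_0$ be the set of sites with degree greater than $k\alpha_k-q$. A degree is binomial with mean at most $(1-\epsilon)k\alpha_k$. By the Chernoff bound, a site lies in $H_0$ with probability at most $\exp(-\epsilon^2k\alpha_k/20)\le\xi/20$. Changing one support changes $|H_0|$ by at most $k$, so the bounded differences inequality gives $|H_0|\le\xi n/10$ w.h.p.

Next, w.h.p.,

$$
\text{any }t\text{ constraints with }1\le t\le\xi n\text{ cover more than }(k-\tfrac54)t\text{ sites.}\tag{9}
$$

Indeed, with $v=\lfloor(k-5/4)t\rfloor$, the probability of a violation of size $t$ is at most

$$
\binom{\lfloor\alpha n\rfloor}{t}\binom nv\Bigl(\frac vn\Bigr)^{kt}\le\Bigl(e^{k+1}\alpha k^{5/4}(t/n)^{1/4}\Bigr)^t .
$$

The base is at most $1/2$ for $t\le\xi n$ and tends to zero for each fixed $t$. The sum over $t$ is therefore $o(1)$.

Assume both events. Start with $H=H_0$ and an empty family $\mathcal T$ of constraints. As long as possible, add to $\mathcal T$ either

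- a new constraint with at least two sites in $H$, or
- two new constraints that both meet $H$ and share a site outside $H$,

and then add all their sites to $H$. The first operation adds at most $k-2$ sites, and the second adds at most $2k-3$. Hence,

$$
|H|\le|H_0|+(k-\tfrac32)|\mathcal T|.
$$

While $|\mathcal T|\le\xi n$, comparison with (9) gives $|\mathcal T|\le4|H_0|\le0.4\,\xi n$. Since $\mathcal T$ grows by at most two at a time, this bound holds until the process stops. At that point $|H|\le k\xi n$, the family $\mathcal T$ is exactly the set of constraints supported in $H$, and properties 2 and 3 hold.

It remains to find a product solution. By (9), any $t\ge1$ constraints of $\mathcal T$ cover more than $kt/2$ sites, so one of these sites lies in exactly one of them. We can therefore order $\mathcal T$ so that each constraint has a distinguished site lying in no earlier constraint.

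Process the constraints in this order. Assign arbitrary nonzero vectors to the unassigned sites of the current constraint other than its distinguished site. The constraint becomes one homogeneous linear equation on $\mathbb C^q$ at that site, which has a nonzero solution. Assigning arbitrary nonzero vectors to any sites of $H$ left at the end proves property 1. ∎

## References

[1] D. Achlioptas and Y. Peres, "The threshold for random $k$-SAT is $2^k\log2-O(k)$," *J. Amer. Math. Soc.*, 2004.

[2] J. Ding, A. Sly, and N. Sun, "Proof of the satisfiability conjecture for large $k$," *Ann. of Math.*, 2022.

[3] S. Bravyi, "Efficient algorithm for a quantum analogue of 2-SAT," arXiv:quant-ph/0602108, 2006.

[4] C. R. Laumann, R. Moessner, A. Scardicchio, and S. L. Sondhi, "Phase transitions and random quantum satisfiability," *Quantum Inf. Comput.*, 2010.

[5] C. R. Laumann, A. M. Läuchli, R. Moessner, A. Scardicchio, and S. L. Sondhi, "Product, generic, and random generic quantum satisfiability," *Phys. Rev. A*, 2010.

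[6] A. Ambainis, J. Kempe, and O. Sattath, "A quantum Lovász local lemma," *J. ACM*, 2012.

[7] S. Bravyi, C. Moore, and A. Russell, "Bounds on the quantum satisfiability threshold," in *Proc. Innovations in Computer Science*, 2010.

[8] J. B. Ravelomanana, preprint on a dimension-decay upper bound for random quantum $k$-SAT, 2026. Cited from memory and not used in the proofs.

[9] O. Sattath, S. C. Morampudi, C. R. Laumann, and R. Moessner, "When a local Hamiltonian must be frustration-free," *Proc. Natl. Acad. Sci. USA*, 2016.

[10] K. He, Q. Li, X. Sun, and J. Zhang, "Quantum Lovász local lemma: Shearer's bound is tight," in *Proc. ACM STOC*, 2019.

[11] Y.-Y. Jian, H. D. Pfister, and K. R. Narayanan, "Approaching capacity at high rates with iterative hard-decision decoding," arXiv:1202.6095; *IEEE Trans. Inf. Theory*, 2017.

[12] B. Pittel, J. Spencer, and N. Wormald, "Sudden emergence of a giant $k$-core in a random graph," *J. Combin. Theory Ser. B*, 1996.

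[13] J. Justesen and T. Høholdt, "Analysis of iterated hard decision decoding of product codes with Reed–Solomon component codes," in *Proc. IEEE Inf. Theory Workshop*, 2007.

[14] A. Jiménez Felström and K. S. Zigangirov, "Time-varying periodic convolutional codes with low-density parity-check matrix," *IEEE Trans. Inf. Theory*, 1999.

[15] S. Kudekar, T. J. Richardson, and R. L. Urbanke, "Threshold saturation via spatial coupling: Why convolutional LDPC ensembles perform so well over the BEC," *IEEE Trans. Inf. Theory*, 2011.

[16] H. Gebauer, T. Szabó, and G. Tardos, "The local lemma is asymptotically tight for SAT," *J. ACM*, 2016.
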